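\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Generic well-posedness and non-uniqueness]{Generic well-posedness and non-uniqueness for the stationary vacuum boundary value problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An proved that the boundary map on the moduli space of asymptotically flat stationary vacuum spacetimes is Fredholm of index zero. We show that it is a local diffeomorphism at an open and dense set of smooth solutions, but that it is not injective, even locally. There are Bartnik data with positive Gauss and mean curvature, bounding a ball of nonnegative scalar curvature, which have two non-isometric static vacuum extensions. This disproves the uniqueness part of Bartnik's static extension conjecture and the local well-posedness conjecture of An and Huang.
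\end{abstract}
\maketitle

\section{Introduction}
A Lorentzian 4-manifold $(V^{(4)},g^{(4)})$ is stationary if it carries a time-like Killing field $\partial_t$. The familiar vacuum examples are the Minkowski spacetime and the outer regions of the Schwarzschild and Kerr spacetimes. In the projection formalism one passes to the space $S$ of orbits of $\partial_t$ and writes
$$g^{(4)}=-N^2(dt+\theta)^2+g,$$
where $g$ is a Riemannian metric, $N>0$ a function and $\theta$ a 1-form on $S$. We consider the exterior problem, in which $S$ is the complement of the open unit ball in $\R^3$. For a vacuum spacetime the twist form $-\frac12N^3\star d\theta$ is then the differential of a function $\phi$, and the field equations for $G=(g,N,\phi)$ are
\begin{equation}\label{vac}
\begin{cases}
Ric_g=N^{-1}\nabla^2N+2N^{-4}(d\phi\otimes d\phi-|d\phi|^2g),\\
\Delta N=-2N^{-3}|d\phi|^2,\\
\dv(N^{-3}d\phi)=0.
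\end{cases}
\end{equation}
A solution with $\phi=0$ is called static.

Let $\nu$ be the unit normal of $\partial S$ pointing towards infinity, $g^T$ the induced metric and $H_g$ the mean curvature. An \cite{A1} proved that the boundary data
\begin{equation}\label{Pi}
\Pi(G)=(g^T,\,H_g,\,\nu(\phi))
\end{equation}
are elliptic for \eqref{vac}, and that $\Pi$ is a Fredholm map of index zero on the moduli space of asymptotically flat solutions. This extends the static theory of Anderson and Khuri \cite{AK}. It leaves open when $\Pi$ is invertible.

For static solutions $\Pi$ reduces to the Bartnik data $(g^T,H_g)$, and the question is well known. Bartnik \cite[Conjecture 7]{B} conjectured that the boundary data of a compact body with nonnegative scalar curvature and mean convex boundary have exactly one asymptotically flat static vacuum extension. An and Huang \cite[Conjecture 2]{AH2} conjectured that the problem is locally well-posed at every static solution. Local well-posedness is known near Euclidean exterior regions \cite{M,An1,AH1,AH3}, near Schwarzschild spheres \cite{AAEH,E1}, and for generic analytic boundaries in a static background \cite{AH2}. For the stationary problem, with Bartnik's spacetime data, there are results near round spheres in the Minkowski and Schwarzschild spacetimes \cite{A2,E2}. In the negative direction, Anderson \cite{An2} showed that existence fails for data with small mean curvature, and gave reasons to expect that uniqueness also fails. We know of no earlier proof of non-uniqueness for the exterior problem.

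Call a solution \emph{regular} if the linearization of $\Pi$ there has no kernel modulo diffeomorphisms (Definition \ref{regdef}). Our first theorem imposes no smallness, symmetry or staticity.

\begin{theorem}\label{T1}
The regular solutions form an open and dense subset of the space of smooth asymptotically flat solutions of \eqref{vac}. At a regular solution $\bar G$ the map $\Pi$ is a local diffeomorphism: all data close to $\Pi(\bar G)$ are induced by a solution close to $\bar G$, which depends smoothly on the data and is unique near $\bar G$ up to diffeomorphisms fixing $\partial S$.
\end{theorem}

After setting up the gauge in \S2 and treating the flat solution in \S3, we prove this in \S4 by moving the boundary out to infinity along a real-analytic path. The argument does not need the boundary conditions to be variational.

One would like to remove the word ``dense'' from Theorem \ref{T1}. The second theorem shows that this is impossible, even in a very restricted class of data. For $0<\mu<\frac12$ and $0\le s<1$ consider the static solutions of Zipoy and Voorhees \cite{Z,V}, written in polar coordinates on $S=\{r\ge1\}$ as
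\begin{equation}\label{ZV}
\begin{split}
g_s&=N_s^{-2}\Big[\lambda^{\mu^2-1}\big(dr^2+(r^2-s^2)d\vartheta^2\big)+(r^2-s^2)\sin^2\vartheta\,d\varphi^2\Big],\\
N_s&=\Big(\frac{r-s}{r+s}\Big)^{\mu/2},\qquad \lambda=\frac{r^2-s^2}{r^2-s^2\cos^2\vartheta}.
\end{split}
\end{equation}
The metric $g_0$ is Euclidean, and $g_s$ has mass $\mu s$. Let $(\gamma_s,H_s)$ be the Bartnik data of $g_s$, and put
$$s_\mu=(1-e^{-1/\mu})^{1/2}.$$

\begin{theorem}\label{T2}
The following hold for every sufficiently small $\mu>0$.
\begin{itemize}
\item[(a)] For $0<s\le s_\mu$, the metric $\gamma_s$ has positive Gauss curvature and $H_s>0$. The pair $(\gamma_s,H_s)$ is the boundary data of a smooth conformally flat $3$-ball with nonnegative scalar curvature and no closed minimal surfaces.
\item[(b)] There are $s_j\to s_*$ in $(0,s_\mu]$, and smooth asymptotically flat static vacuum solutions $(\hat g_j,\hat N_j)\to(g_{s_*},N_{s_*})$ on $S$, such that $\hat g_j$ has Bartnik data $(\gamma_{s_j},H_{s_j})$ and is not isometric to $g_{s_j}$. Both metrics are foliated by spheres of positive mean curvature.
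\item[(c)] The metric $g_{s_\mu}$ is a limit of scalar-flat metrics with the same Bartnik data and strictly smaller ADM mass.
\end{itemize}
\end{theorem}

Parts (a) and (b) disprove the uniqueness assertion in Bartnik's conjecture, as well as \cite[Conjecture 2]{AH2}, and they show that $\Pi$ is not locally injective. Part (c) shows that a static extension with outer-minimizing boundary need not minimize the mass, even locally. This is in contrast with the local minimality proved in \cite{AH3} near a fixed Euclidean region.

Theorem \ref{T2} is proved in \S5. It was suggested by the following picture, which is not used in the proof. The source of \eqref{ZV} is a thin rod, compressed by its own gravity. As $s$ grows, the boundary becomes a slender spheroid around the rod and buckles like an Euler column. We construct a bending deformation on which the second variation of the mass is negative, and obtain the second solution by bifurcation. Some computations are collected in \S6.

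\medskip
\noindent\emph{Remark.} Theorem \ref{T1} concerns the data \eqref{Pi}, not the spacetime data of \cite{A2,E2}. Its static case is essentially contained in \cite{AH2}. We do not determine whether the metrics $\hat g_j$ are axisymmetric, or whether uniqueness fails on an open set of data.

\section{Background Discussion}
\subsection{Asymptotic flatness}
Fix $m\ge2$, $0<\alpha<1$ and $\frac12<q<1$. We write $C^{k,\alpha}_a$ for the weighted H\"older space of tensor fields on $S$ whose derivatives of order $j\le k$ are $O(r^{-a-j})$. Let $G_0=(g_0,1,0)$ be the flat solution. A triple $G$ is \emph{asymptotically flat} if $G-G_0\in C^{m,\alpha}_q$. It is \emph{smooth} if this holds for every $m$, and smooth triples are given the topology of all these norms. Boundary data are measured in $C^{m,\alpha}\times C^{m-1,\alpha}\times C^{m-1,\alpha}$.

Our conventions are $\Delta=\tr\nabla^2$, $\delta=-\dv$ and $\delta^*Y=\frac12L_Yg$. The scalar curvature is $R$, the Einstein tensor is $Ein$, and a prime denotes linearization.

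As in \cite{AH2}, diffeomorphisms fix $\partial S$ pointwise but may move the chart at infinity by a Euclidean motion. Fix a cutoff function $\chi_\infty$ which is $0$ near $\partial S$ and $1$ near infinity, and let
$$\mathcal X^k=\{Y+\chi_\infty Z:\ Y\in C^{k,\alpha}_{q-1},\ Y|_{\partial S}=0,\ Z\in\mathfrak{so}(3)\},\qquad \mathcal X=\mathcal X^{m+1}.$$

\subsection{The gauge}
Let $\bar G=(\bar g,\bar N,\bar\phi)$ be a smooth solution. The operators $\delta,\delta^*$ and unmarked integrals refer to $\bar g$. We use the divergence gauge of \cite{AK,A1}, completed by finitely many orthogonality conditions as in \cite{AH1}.

For $k\ge2$ consider the map $X\mapsto\delta L_X\bar g$ from $\mathcal X^k$ to $C^{k-2,\alpha}_{q+1}$. It is an elliptic Dirichlet problem with a non-exceptional weight, so it is Fredholm \cite{LM}. Its cokernel is represented by solutions of $\delta\delta^*Y=0$ with $Y|_{\partial S}=0$ and $Y=O(r^{q-2})$. Integration by parts shows that such a $Y$ is a Killing field. A Killing field vanishing on a hypersurface is zero, so the map is surjective.

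Choose a basis $X_1,\dots,X_n$ of its kernel, and set
$$\sigma_i=r^{-4}L_{X_i}\bar g,\qquad \ell_i(h)=\int_S\langle h,\sigma_i\rangle.$$
The tensors $L_{X_i}\bar g$ are linearly independent. Hence
\begin{equation}\label{iso}
X\mapsto\big(\delta L_X\bar g,\ \ell(L_X\bar g)\big)\ \text{ is an isomorphism }\ \mathcal X^k\to C^{k-2,\alpha}_{q+1}\times\R^n.
\end{equation}
If $\bar g$ depends smoothly on a real parameter, the $X_i$ can be chosen to do so. The same holds locally for analytic dependence.

\subsection{The boundary value problem}
The system \eqref{vac} is equivalent to the vanishing of the Euler--Lagrange expressions of
$$I(G)=\int(-NR_g+2N^{-3}|d\phi|^2)\,dV_g,$$
which are
\begin{align*}
E&=N\,Ein_g-\nabla^2N+(\Delta N)g-2N^{-3}\big(d\phi\otimes d\phi-\tfrac12|d\phi|^2g\big),\\
F&=-R_g-6N^{-4}|d\phi|^2,\qquad W=-4\dv(N^{-3}d\phi).
\end{align*}
Diffeomorphism invariance gives $2\dv_gE=F\,dN+W\,d\phi$. Define $\mathbf E$ by $\langle\mathbf E,k\rangle_{\bar g}dV_{\bar g}=\langle E,k\rangle_gdV_g$ for all $k$. With $h=g-\bar g$, put
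$$\mathcal P(G)=\Big(\mathbf E+\delta^*\delta h+\sum_i\ell_i(h)\sigma_i,\ F,\ W;\ \ \delta h|_{\partial S},\ \Pi(G)\Big).$$
This is a smooth map near $\bar G$ in $C^{m,\alpha}_q$, with its first three components in $C^{m-2,\alpha}_{q+2}$. Let $L$ be its linearization at $\bar G$. The next lemma is the ellipticity theorem of \cite{A1} in a slightly different gauge.

\begin{lemma}\label{fred}
The operator $L$ is elliptic, and Fredholm of index zero.
\end{lemma}
\begin{proof}
Freeze the coefficients, so that $\bar g=g_0$ and $\bar N=c>0$. The variation of $\phi$ decouples and solves a Neumann problem. The variation $(h,v)$ of $(g,N)$ solves
$$c\,Ein'(h)-\nabla^2v+(\Delta v)g_0+\delta^*\delta h=0,\qquad R'(h)=0.$$
By \cite{ADN} we must exclude two kinds of nonzero solutions. The first are plane waves with real nonzero frequency. The second are decaying solutions on a half-space, with tangential frequency $\eta\ne0$, which satisfy $\delta h=0$, $h^T=0$ and $H'(h)=0$ on the boundary.

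In both cases the divergence of the first equation is $\delta\delta^*\delta h=0$, so $\delta h=0$. Then $\Delta v=0$ and $Ric'(ch+2vg_0)=0$. In dimension three this gives $ch=-2vg_0+L_Xg_0$ for a vector field $X$ of the same kind. For a plane wave $v=0$, and $\delta\delta^*X=0$ forces $X=0$. On the half-space, the component of $h^T$ orthogonal to $\eta$ gives $v=0$ on the boundary, hence everywhere. The remaining components give $X^T=0$ on the boundary, and $cH'(h)=|\eta|^2\langle X,\nu\rangle=0$. Again $\delta\delta^*X=0$ forces $X=0$.

Thus $L$ is Fredholm \cite{LM}. The argument applies to any asymptotically flat triple, so the index may be computed at $G_0$. There the problem is formally self-adjoint, cf.\ \S3. The rate $q$ and the dual rate $1-q$ lie in the interval $(0,1)$, which contains no exceptional weight. So the index is zero.
\end{proof}

\begin{lemma}\label{gauge}
If $G$ is close to $\bar G$ and the first four components of $\mathcal P(G)$ vanish, then $\delta h=0$, $\ell(h)=0$ and $G$ solves \eqref{vac}. The linearized statement holds for $L$.
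\end{lemma}
\begin{proof}
Since $F=W=0$, the tensor $E$ is divergence free. For $X=Y+\chi_\infty Z\in\mathcal X^m$, the integral $\int\langle\mathbf E,L_Xg\rangle$ is therefore twice the flux of $E(X,\cdot)$ at infinity. The contribution of $Y$ is $O(r^{1-2q})$.

For the contribution of $Z$, write $E$ as its linearization at $G_0$ plus $O(r^{-2-2q})$. The error again contributes $O(r^{1-2q})$. The linear part is symmetric and identically divergence free, also after $G-G_0$ is extended over the ball. Its flux against the Killing field $Z$ is thus zero.

Hence $\int\langle\mathbf E,L_Xg\rangle=0$. As $\delta h=0$ on $\partial S$, the first equation gives
$$\int_S\langle\delta h,\delta L_Xg\rangle+\ell(h)\cdot\ell(L_Xg)=0.$$
By \eqref{iso} with $k=m$, and since $g$ is close to $\bar g$, we can choose $X$ with $\delta L_Xg=\delta h$ and $\ell(L_Xg)=\ell(h)$. Both therefore vanish. The linear case is identical.
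\end{proof}

\begin{definition}\label{regdef}
A smooth solution $\bar G$ is \emph{regular} if every $C^{m,\alpha}_q$ solution of the linearization of \eqref{vac} at $\bar G$, with vanishing linearized boundary data, equals $L_X\bar G$ for some $X\in\mathcal X$.
\end{definition}

\begin{proposition}\label{wp}
The solution $\bar G$ is regular if and only if $L$ is an isomorphism. Regularity is an open condition, independent of $m$, and it implies the local well-posedness stated in Theorem \ref{T1}.
\end{proposition}
\begin{proof}
By \eqref{iso} and Lemma \ref{gauge}, $\ker L$ is isomorphic to the space of linearized solutions with vanishing data, modulo the fields $L_X\bar G$. Lemma \ref{fred} and elliptic regularity give the first assertions. If $L$ is invertible, the inverse function theorem and Lemma \ref{gauge} give, for all nearby data, exactly one nearby solution with $\delta h=0$ and $\ell(h)=0$. It depends smoothly on the data.

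It remains to bring any nearby solution $G$ into this gauge. For small $X=Y+\chi_\infty Z\in\mathcal X$ let $\Psi(x)=\exp(\chi_\infty Z)x+Y(x)$. Consider the two gauge conditions for $g-\Psi^*\bar g$, formed with $\Psi^*\bar g$ and $\Psi^*\sigma_i$. They are $C^1$ in $(X,g)$ because $\bar g$ and $\sigma_i$ are smooth. Their derivative in $X$ at $(0,\bar g)$ is minus the map \eqref{iso}. So they hold for some small $X$. Then $(\Psi^{-1})^*G=\bar G+(\Psi^{-1})^*(G-\Psi^*\bar G)$ is close to $\bar G$ and satisfies the gauge conditions.
\end{proof}

\section{Second variation}
In this section $\bar G$ is static. Then $L$ is the direct sum of an invertible Neumann problem for $\phi$ and an operator on pairs $(h,v)$. The latter has index zero, and we also call it $L$.

For $(g,N)=(\bar g+h,\bar N+v)$ with $h^T=0$, consider the Regge--Teitelboim functional
$$\mathcal F(h,v)=16\pi m_{\rm ADM}(g)-\int_SNR_g\,dV_g+2\int_{\partial S}N(H_g-H_{\bar g}).$$
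When its first two terms are combined before the limit at infinity is taken, $\mathcal F$ is smooth on $C^{m,\alpha}_q$. Its derivative in a direction $(k,w)$ with $k^T=0$ is
\begin{equation}\label{first}
\int_S\big(\langle E,k\rangle_g-wR_g\big)dV_g+2\int_{\partial S}w(H_g-H_{\bar g});
\end{equation}
see \cite[Proposition 3.7]{AK} and \cite[\S2.2]{AH2}. The Hessian at the origin is therefore $Q(h,k)+b(h,w)+b(k,v)$, where
$$Q(h,k)=\int_S\langle E'(h,0),k\rangle,\qquad b(h,w)=-\int_SwR'(h)+2\int_{\partial S}wH'(h).$$
Write $Q(h)=Q(h,h)$, $\beta(h)=\dv h-d\tr h$ and $\omega_h=h(\nu,\cdot)^T$. The following lemma is proved in \S6.1; compare \cite[\S\S2--3]{AH3}.

\begin{lemma}\label{forms}
If $h^T=0$, then
\begin{align}
b(h,w)&=\int_S\big(\langle\beta(h),dw\rangle+w\langle Ric,h\rangle\big)+\int_{\partial S}\langle\omega_h,dw\rangle,\label{bform}\\
Q(h)&=\frac12\int_S\bar N\big(|\nabla h|^2+|d\tr h|^2-2|\delta h|^2\big)+b(h,\bar N\tr h)+\mathcal R(h),\label{Qform}
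\end{align}
where $|\mathcal R(h)|\le C\int_S(r^{-1-q}|h||\nabla h|+r^{-2-q}|h|^2)+C\int_{\partial S}|h|^2$.
\end{lemma}

Let $\dot H^1$ be the completion, in the norm $\|\partial\cdot\|_{L^2}$, of the compactly supported smooth fields on $S$, with no boundary condition. It contains $C^{m,\alpha}_q$. Let $\mathcal H$ be the space of symmetric tensors $h\in\dot H^1$ with $h^T=0$. By the Hardy and trace inequalities, $Q$ and $b$ extend continuously to $\mathcal H\times\mathcal H$ and $\mathcal H\times\dot H^1$. The linearized constraints $R'(h)=0$ and $H'(h)=0$ define, in weak form, the space
$$\mathcal T=\{h\in\mathcal H:\ b(h,\cdot)=0\}.$$
For $X\in\mathcal X$ the pair $(L_X\bar g,X(\bar N))$ solves the linearized equations with vanishing data. Hence
\begin{equation}\label{inv}
L_X\bar g\in\mathcal T,\qquad Q(L_X\bar g,k)=0\quad\text{for all }k\in\mathcal T.
\end{equation}
We also use the gauge-fixed form
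$$\hat Q(h)=Q(h)+\|\delta h\|_{L^2}^2+|\ell(h)|^2.$$

\begin{lemma}\label{pot}
A solution of $\nabla^2v=v\,Ric$ with $|v|+r|dv|=O(r^{-q})$ vanishes. In particular, if $v\in C^{m,\alpha}_q$ and $b(\cdot,v)=0$, then $v=0$.
\end{lemma}
\begin{proof}
Let $M(t)=\sup_{r\ge t}r^q(|v|+r|dv|)$. Integrating the equation twice along rays from infinity gives $M(t)\le Ct^{-q}M(t)$. So $v=0$ near infinity, and then everywhere by the ODE along geodesics. If $b(\cdot,v)=0$, then $v\,Ric-\nabla^2v+(\Delta v)\bar g=0$, and the trace of this equation is $\Delta v=0$.
\end{proof}

The next lemma is the positivity of Choquet-Bruhat and Marsden \cite{CM}, in the form used for exterior regions in \cite{AH3}.

\begin{lemma}\label{flat}
At $G_0$ we have $\hat Q(h)>0$ for all nonzero $h\in\mathcal T\cap C^{m,\alpha}_q$, and $G_0$ is regular.
\end{lemma}
\begin{proof}
Since $h^T=0$, there is a compactly supported $X\in\mathcal X$ such that $k=h-L_Xg_0$ vanishes on $\partial S$. Extend $k$ by zero to $\R^3$. By \eqref{bform}, $\dv\beta(k)=0$ on $\R^3$. Let $a(\xi)$ be the restriction of the Fourier transform $\hat k(\xi)$ to the plane $\xi^\perp$. The constraint says that $\tr a=0$, and \eqref{inv} and Plancherel's formula give
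$$Q(h)=Q(k)=\frac12\int|\xi|^2\big(|a|^2-|\tr a|^2\big)\,d\xi\ge0.$$
If equality holds, the linearized curvature of $k$ vanishes, so $k=L_Yg_0$ on $\R^3$. After subtracting a Killing field, $Y=0$ on the ball. The second derivatives of $Y$ are linear combinations of first derivatives of $k$, and integration along rays shows that $Y\in\mathcal X$. Thus $Q(h)=0$ only if $h=L_{X+Y}g_0$, and \eqref{iso} gives the first assertion.

If $L(h,v)=0$, then $h\in\mathcal T$ and $\hat Q(h)=-b(h,v)=0$. So $h=0$, and then $v=0$ by Lemma \ref{pot}.
\end{proof}

\section{Genericity Theorem}
\begin{lemma}\label{anal}
Let $G_t$ be a family of smooth solutions over an open interval, real-analytic in $t$ in each of the norms $C^{k,\alpha}_q$. If one $G_t$ is regular, then the set of non-regular parameters has no accumulation point in the interval.
\end{lemma}
\begin{proof}
Near each parameter, the operators $L_t$ of \S2 can be chosen to form an analytic family of Fredholm operators of index zero. Their invertibility is then locally equivalent to the non-vanishing of an analytic function, the determinant of a Schur complement. By Proposition \ref{wp} it does not depend on the choices. So the set of accumulation points is open and closed, and it does not contain the regular parameter.
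\end{proof}

\begin{lemma}\label{large}
The restriction of a smooth solution $G$ to $\{r\ge r_1\}$ is regular for all large $r_1$.
\end{lemma}
\begin{proof}
Pull $G$ back by $x\mapsto r_1x$ and divide the metric by $r_1^2$. This preserves \eqref{vac} and regularity. The resulting solution differs from $G_0$ by $O(r_1^{-q})$ in every norm $C^{k,\alpha}_q$. Now apply Lemma \ref{flat} and openness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Proposition \ref{wp}, only density remains. Let $G$ be a smooth solution and let $r_1$ be as in Lemma \ref{large}. Choose a compactly supported smooth function $\chi$ on $[1,\infty)$ with $\chi(1)=1$, $0\le\chi\le1$ and $|\chi'|<1/r_1$. For small $\epsilon>0$ and $0\le t\le1$, the maps
$$\Phi_t(x)=x+\big((1-t)\epsilon+t(r_1-1)\big)\chi(r)\,x/r$$
embed $S$ in its interior. The solution $\Phi_1^*G$ is regular, and $\Phi_0^*G\to G$ as $\epsilon\to0$. So it suffices to approximate $\Phi_0^*G$ by regular solutions.

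Harmonic coordinates for $N^2g$ give the interior of $S$ a real-analytic structure in which $G$ is analytic \cite{MH}. By the Morrey--Grauert theorem \cite{Gr}, there is an analytic embedding $\iota$ of this manifold in a Euclidean space. Let $\pi$ be the nearest point projection from a neighborhood of the image, followed by $\iota^{-1}$. It is analytic. Set
$$P_t=\sum_{j=0}^d\binom djt^j(1-t)^{d-j}\,\iota\circ\Phi_{j/d},\qquad\Psi_t=\pi\circ P_t.$$
As $d\to\infty$, the Bernstein polynomials $P_t$ converge to $\iota\circ\Phi_t$ in $C^1$, uniformly in $t\in[0,1]$. They equal $\iota$ outside a fixed compact set. So for large $d$ the maps $\Psi_t$ are embeddings, equal to the identity outside that set, with $\Psi_0=\Phi_0$ and $\Psi_1=\Phi_1$.

The triple $\pi^*G$ is analytic and $P_t$ is polynomial in $t$. Hence $\Psi_t^*G=P_t^*(\pi^*G)$ is an analytic family of smooth solutions on a neighborhood of $[0,1]$. It is regular at $t=1$. By Lemma \ref{anal} it is regular for all but finitely many $t\in[0,1]$, and we let $t\to0$.
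\end{proof}

\noindent\emph{Remark.} For a Kerr solution of mass $M>0$, radial shifts in Boyer--Lindquist coordinates are already analytic in the parameter. So the exterior of the coordinate sphere of radius $r_1>2M$ is regular, except for $r_1$ in a bounded set with no accumulation point in $(2M,\infty)$.

\section{Non-uniqueness Theorem}
The solutions \eqref{ZV} are smooth across the axis, because $\lambda^{-1}=1+s^2\sin^2\vartheta/(r^2-s^2)$. They depend smoothly on $s\in[0,1)$, and $N_s\le1$. For $s>0$ we put $x=r/s$ and divide the metric by $s^2$. This identifies $(S,g_s,N_s)$ with the region $\{x\ge1/s\}$ in
\begin{equation}\label{ZV2}
g=N^{-2}\big[\lambda^{\mu^2-1}(dx^2+a\,d\vartheta^2)+a\sin^2\vartheta\,d\varphi^2\big],\qquad N=\Big(\frac{x-1}{x+1}\Big)^{\mu/2},
\end{equation}
where $a=x^2-1$ and $\lambda=a/(x^2-\cos^2\vartheta)$.

\subsection{The boundary data}
The following lemma is proved by direct computation in \S6.2.

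\begin{lemma}\label{geom}
Let $0<\mu<\frac12$. All coordinate spheres of $g_s$ have positive mean curvature. For $0<s\le s_\mu$ the Gauss curvature of $\gamma_s$ is positive and non-constant, and $H_s<H^0_s$, where $H^0_s$ is the mean curvature of the isometric embedding of $\gamma_s$ in $\R^3$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T2}(a)]
We lower the mean curvature of the Euclidean body, as is customary for fill-ins; compare \cite{J}. Let $\Omega\subset\R^3$ be the convex body bounded by $\gamma_s$, and let $t$ be the distance to $\partial\Omega$. Extend $f=\frac14(H^0_s-H_s)>0$ constantly along the normals. For $C$ large and then $t_0$ small, the function $u=ft-Ct^2$ is positive and superharmonic on $\{0<t\le t_0\}$.

Choose a smooth concave nondecreasing function $\Theta$ which is the identity near $0$ and is constant beyond $\frac12\min_{t=t_0}u$. Then $\psi=1+\Theta(u)$ extends by a constant to a smooth superharmonic function on $\Omega$. The metric $\psi^4g_0$ has nonnegative scalar curvature, and its boundary data are $(\gamma_s,H^0_s-4f)=(\gamma_s,H_s)$.

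The parallel surfaces with $t\le t_0$ have Euclidean mean curvature at least $H^0_s$, and $\partial_t\psi\le f$. So their mean curvature in $\psi^4g_0$ is at least $\psi^{-2}H_s>0$. The remaining core is flat and convex. The maximum principle excludes closed minimal surfaces.
\end{proof}

\subsection{A deformation which lowers the mass}
\begin{proposition}\label{neg}
If $\mu$ is sufficiently small, then at $(g_{s_\mu},N_{s_\mu})$ there is $h\in\mathcal T$ with $\hat Q(h)<0$.
\end{proposition}
\begin{proof}
Throughout the proof $\Lambda=\log(1/\mu)$, and constants are independent of $\mu$.

\smallskip
\emph{Step 1: the metric near the middle of the rod.} In the Weyl coordinates $\bar\rho=\sqrt a\sin\vartheta$, $\bar z=x\cos\vartheta$, the metric \eqref{ZV2} is
$$N^{-2}\big[\lambda^{\mu^2}(d\bar\rho^2+d\bar z^2)+\bar\rho^2d\varphi^2\big].$$
The functions $x$ and $\cos\vartheta$ equal $\frac12(r_+\pm r_-)$, where $r_\pm^2=\bar\rho^2+(\bar z\pm1)^2$. So they are smooth near the origin in the associated Cartesian coordinates, with values $1$ and $0$ there. Using $a=\bar\rho^2/\sin^2\vartheta$ we get
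$$\lambda=\bar\rho^2e^{\psi_1},\qquad\frac{x-1}{x+1}=\tfrac14\bar\rho^2e^{\psi_2},$$
where $\psi_1,\psi_2$ are smooth, independent of $\mu$, and zero at the origin.

Put $(\bar\rho,\bar z)=e^{-1/(4\mu)}(\rho,z)$, let $(y_1,y_2,z)$ be the Cartesian coordinates belonging to $(\rho,\varphi,z)$, and let
$$D=\{\mu<\rho<2,\ |z|<2\}.$$
On $\bar D$ we have $x^2-1\ge\mu^2e^{-1/(2\mu)}>s_\mu^{-2}-1$ for small $\mu$. So $\bar D$ lies in the interior of $S$. Multiplying $g$ and $N$ by positive constants affects neither the constraint nor the sign of $Q$ on tensors supported in $\bar D$. We may therefore take $G=(g,N)$ to be
$$N=\rho^\mu e^{\mu\psi_2/2},\qquad g=N^{-2}\big[e^{-\mu/2}\rho^{2\mu^2}e^{\mu^2\psi_1}(d\rho^2+dz^2)+\rho^2d\varphi^2\big].$$
Here $\psi_1,\psi_2=O(e^{-1/(4\mu)})$ in $C^2(D)$. Until Step 6, $G_0=(g_0,1)$ denotes the flat pair in the coordinates $(y_1,y_2,z)$. With
$$B=\Big(-2(\log\rho)\,g_0-\tfrac12(d\rho^2+dz^2),\ \log\rho\Big),$$
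we have on $D$, for $j\le2$,
\begin{equation}\label{exp}
|\partial^jB|\le C\Lambda\rho^{-j},\qquad|\partial^j(G-G_0-\mu B)|\le C\mu^2\Lambda^2\rho^{-j}.
\end{equation}

\smallskip
\emph{Step 2: comparison with the flat forms.} Call a tensor \emph{odd} if it changes sign under pull-back by each of the reflections $y_1\mapsto-y_1$ and $z\mapsto-z$. Both reflections preserve $G$. Let $\mathcal O$ be the space of odd symmetric tensors in $H^1_0(D)$, and $\mathcal V$ the space of odd functions in $H^1(D)$. Give both the norm $\|\cdot\|=\|\partial\cdot\|_{L^2(D)}$. By symmetry, the zero extension of $h\in\mathcal O$ lies in $\mathcal T$ as soon as $b(h,w)=0$ for all $w\in\mathcal V$.

Integrating radially from $\rho=\mu$, and using that odd functions have mean zero on circles, we obtain
$$\|h/\rho\|_{L^2}\le C\Lambda\|h\|\quad(h\in\mathcal O),\qquad\|w/\rho\|_{L^2}\le\|w\|\quad(w\in\mathcal V).$$

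For an arbitrary pair $G$ on $D$, let $Q_G$ be the Hessian of $I=-\int NR_g\,dV_g$ in the metric variable, on $H^1_0(D)$. For static $G$ this is $Q$. Its integrand is a sum of terms
$$\partial h\,\partial k,\qquad\partial G\,(h\,\partial k+k\,\partial h),\qquad\partial^2G\,hk,\qquad(\partial G)^2hk,$$
with coefficients that are smooth functions of $G$. Let $Q_0,b_0$ be the forms at $G_0$, and let $\dot Q$ be the derivative of $Q_G$ at $G_0$ in the direction $B$. From \eqref{bform}, \eqref{exp} and the two inequalities above, the norms of these forms on $\mathcal O\times\mathcal O$ and $\mathcal O\times\mathcal V$ satisfy
\begin{equation}\label{comp}
\|Q-Q_0\|\le C\mu\Lambda^3,\quad\|Q-Q_0-\mu\dot Q\|\le C\mu^2\Lambda^4,\quad\|b-b_0\|\le C\mu\Lambda^2.
\end{equation}

\smallskip
\emph{Step 3: solving the constraint.} We claim that for every $f\in\mathcal V^*$ there is $k\in\mathcal O$ with
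\begin{equation}\label{right}
b(k,\cdot)=f\ \text{ on }\mathcal V,\qquad\|k\|\le C\|f\|.
\end{equation}
By \eqref{comp} and a Neumann series, it suffices to construct a bounded linear right inverse for $b_0$.

The domain $D$ is the union of four sectors of opening $2\pi/3$, bisected by the half-axes of $y_1$ and $y_2$. For $\mu<\frac13$, each sector is star-shaped with respect to the ball of radius $\frac1{10}$ about the point $\rho=1$, $z=0$ of its bisector. Adjacent sectors overlap in sets of volume bounded below. Bogovski\u{\i}'s theorem \cite[Theorem III.3.1]{G} therefore gives a linear right inverse of the divergence, from the functions of mean zero in $L^2(D)$ to $H^1_0(D;\R^3)$, with norm bounded independently of $\mu$.

Write $f(w)=\int_D\langle du,dw\rangle$ with $u\in\mathcal V$ and $\|u\|=\|f\|$. Each $\partial_iu$ is odd in at least one variable, so it has mean zero. Solve $\partial_jp_{ij}=\partial_iu$ with $p\in H^1_0(D)$ and $\|p\|\le C\|f\|$. The integral $\int_D\partial_jp_{ij}\,\partial_iw$, for $w\in\mathcal V$, does not change if we transpose $p$ or replace it by its odd part. So we may take $p\in\mathcal O$. Then $k=p-\frac12(\tr p)g_0$ has $\beta(k)=\dv p$, and $b_0(k,\cdot)=f$.

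\smallskip
\emph{Step 4: bending the rod.} Fix a nonzero odd function $\xi\in C_c^\infty(-1,1)$, and a cutoff $\chi(\rho)$ equal to $1$ for $\rho\le1$ and to $0$ for $\rho\ge\frac32$. On $\R^3$ set
$$X=\chi(\rho)\big(\xi(z)\,\partial_{y_1}-y_1\xi'(z)\,\partial_z\big),\qquad h_0=L_Xg_0.$$
The tensor $h_0$ is odd. For $\rho\le1$ it equals $-2y_1\xi''dz^2$, so it vanishes on the axis. Let $\eta=\eta_0(\rho/\mu)$, where $\eta_0$ is a fixed cutoff equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Put $h_1=\eta h_0\in\mathcal O$. Then
\begin{equation}\label{cut}
|h_1|\le C\rho,\quad|\partial h_1|\le C,\quad|\partial^2h_1|\le C/\rho,\quad\|\partial(h_1-h_0)\|_{L^2(\R^3)}\le C\mu.
\end{equation}

On $\R^3$ we have $Q_0(h_0,\cdot)=0$ and $\dv\beta(h_0)=0$. The first identity and \eqref{cut} give $|Q_0(h_1)|\le C\mu^2$, and $|Q_0(h_1,k)|\le C\mu\|k\|$ for $k\in\mathcal O$. The second gives, for $w\in\mathcal V$,
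$$b_0(h_1,w)=\int_D\langle\beta(h_1-h_0),dw\rangle+\int_D\big\langle\beta(h_0),d\big((1-\eta)w\big)\big\rangle=O(\mu)\|w\|.$$
Here we used $|d\eta|\le C/\rho$ and $\|w/\rho\|_{L^2}\le\|w\|$. By \eqref{comp} and \eqref{right} there is $k\in\mathcal O$ with $\|k\|\le C\mu\Lambda^2$ such that $h=h_1+k\in\mathcal T$. Expanding with \eqref{comp},
\begin{equation}\label{main}
Q(h)=\mu\,\dot Q(h_1)+O(\mu^2\Lambda^5).
\end{equation}

\smallskip
\emph{Step 5: the leading term.} For a tensor $k$, let $\mathcal N(k)$ be the second derivative at $t=0$ of the Euler--Lagrange density of $I$ at $(g_0+tk,1)$. It is a sum of terms $k\,\partial^2k$ and $\partial k\,\partial k$ with constant coefficients. The symmetry of the third derivative of $I$ gives $\dot Q(h_1)=\int\langle B,\mathcal N(h_1)\rangle$. By \eqref{cut}, $\mathcal N(h_1)$ is uniformly bounded, and it equals $\mathcal N(h_0)$ for $\rho\ge3\mu$. Since $B$ is locally integrable,
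$$\dot Q(h_1)\to\int_{\R^3}\langle B,\mathcal N(h_0)\rangle\qquad\text{as }\mu\to0.$$

The pull-back of $g_0$ by the map $\mathrm{Id}+tX$ is the flat metric $g_0+th_0+t^2e$, where $e_{ij}=\langle\partial_iX,\partial_jX\rangle$. The Euler--Lagrange density vanishes on it for all small $t$. Differentiating twice,
$$\mathcal N(h_0)=-2\big(Ein'(e),\,-R'(e)\big).$$
Because $\tr Ein'(e)=-\frac12R'(e)$, the two logarithmic terms of $B$ cancel in the pairing. Also $\int Ein'(e)(\partial_z,\partial_z)=0$, as the integrand is a divergence. We are left with
$$\int_{\R^3}\langle B,\mathcal N(h_0)\rangle=\int_{\R^3}Ein'(e)(\partial_\rho,\partial_\rho).$$

Integrating first in $z$ replaces $e$ by the $z$-independent tensor $\int e\,dz$. Let $u(y_1,y_2)$ be its $zz$-component. For a $z$-independent tensor, the components of $Ein'$ in the $(y_1,y_2)$-plane are $\frac12(\Delta u\,\delta_{ij}-\partial_i\partial_ju)$. So the last integral is
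$$\frac12\int_0^\infty\!\!\int_0^{2\pi}\big(\rho^{-1}\partial_\rho u+\rho^{-2}\partial_\varphi^2u\big)\rho\,d\varphi\,d\rho=-\pi u(0)=-\pi\int\xi'(z)^2dz.$$
By \eqref{main},
$$Q(h)=-\pi\mu\int\xi'(z)^2dz+o(\mu),$$
which is negative for small $\mu$.

\smallskip
\emph{Step 6: the gauge.} Fix such a $\mu$, and return to the normalization $\bar g=g_{s_\mu}$. Approximate $h$ in $H^1$ by a tensor $\tilde h\in C_c^\infty(D)$. By \eqref{iso} there is $Y\in\mathcal X$ such that $\delta$ and $\ell$ vanish on $\tilde h-L_Y\bar g$. By \eqref{inv}, $h-L_Y\bar g\in\mathcal T$ and
$$\hat Q(h-L_Y\bar g)=Q(h)+\|\delta(h-\tilde h)\|_{L^2}^2+|\ell(h-\tilde h)|^2.$$
This is negative if the approximation is close enough.
\end{proof}

\subsection{Reduction to finite dimensions}
Fix $\mu$ as in Proposition \ref{neg}. A subscript $s\in[0,s_\mu]$ refers to the background $(g_s,N_s)$, with $\ell_s$ chosen to depend smoothly on $s$. On pairs $\mathbf h=(h,v)\in C^{m,\alpha}_q$ with $h^T=0$, define
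$$\hat{\mathcal F}_s(\mathbf h)=\mathcal F_s(\mathbf h)-\mathcal F_s(0)+\tfrac12\|\delta_sh\|^2_{L^2}+\tfrac12|\ell_s(h)|^2.$$
By \eqref{first}, its Euler--Lagrange equations and natural boundary conditions say that $\mathcal P_s$ takes the same value at $(g_s+h,N_s+v,0)$ as at $(g_s,N_s,0)$. By Lemma \ref{gauge}, small critical points are static vacuum solutions with data $(\gamma_s,H_s)$.

Since $N_s\le1$, formula \eqref{Qform} gives $\kappa,C>0$, independent of $s$, such that for $h\in\mathcal T_s$
$$\hat Q_s(h)\ge2\kappa\|\partial h\|_{L^2}^2-C\mathcal K(h),\qquad\mathcal K(h)=\int_Sr^{-2-q}|h|^2+\int_{\partial S}|h|^2.$$
The form $\mathcal K$ is weakly continuous on $\dot H^1$. Hence there is a map $\tau:\dot H^1\to\R^d$, given by integration against finitely many smooth tensors compactly supported in the interior, with $C\mathcal K(h)\le\kappa\|\partial h\|_{L^2}^2+|\tau(h)|^2$. Indeed, otherwise we would find a bounded sequence with $\mathcal K=1$ converging weakly to zero. Thus
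\begin{equation}\label{coer}
\hat Q_s(h)+|\tau(h)|^2\ge\kappa\|\partial h\|_{L^2}^2\qquad(h\in\mathcal T_s,\ 0\le s\le s_\mu).
\end{equation}

For $c\in\R^d$ consider the functional $\hat{\mathcal F}_s(\mathbf h)+\frac12|\tau(h)-c|^2$. The linearization of its Euler--Lagrange problem at $\mathbf h=0$, $c=0$ differs from $L_s$ by an operator of finite rank, so it has index zero. An element $(h,v)$ of its kernel has $h\in\mathcal T_s$ and $\hat Q_s(h)+|\tau(h)|^2=0$. So $h=0$ by \eqref{coer}, and then $v=0$ by Lemma \ref{pot}.

The implicit function theorem gives a critical point $\mathbf h(s,c)=(h(s,c),v(s,c))$ for all $s\in[0,s_\mu]$ and all $c$ in a fixed ball about $0$. It is smooth in $(s,c)$, and $\mathbf h(s,0)=0$. Let $f_s(c)$ be the critical value. Then
\begin{equation}\label{grad}
f_s(0)=0,\qquad\nabla f_s(c)=c-\tau(h(s,c)).
\end{equation}
If $\nabla f_s(c)=0$, then $\mathbf h(s,c)$ is a critical point of $\hat{\mathcal F}_s$, and it is nonzero when $c\ne0$.

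\begin{lemma}\label{hess}
The Hessian of $f_0$ at $0$ is positive definite. The Hessian of $f_{s_\mu}$ at $0$ has a negative eigenvalue.
\end{lemma}
\begin{proof}
Let $(\dot h,\dot v)$ be the derivative of $\mathbf h(s,\cdot)$ at $0$ in the direction $c$. Then $\dot h\in\mathcal T_s\cap C^{m,\alpha}_q$, and
$$\hat Q_s(\dot h,k)+(\tau(\dot h)-c)\cdot\tau(k)=0\qquad\text{for all }k\in\mathcal T_s.$$
Taking $k=\dot h$ and using \eqref{grad} gives the first equality below, and \eqref{coer} gives the second:
$$\nabla^2f_s(0)(c,c)=\hat Q_s(\dot h)+|\tau(\dot h)-c|^2=\min_{h\in\mathcal T_s}\big(\hat Q_s(h)+|\tau(h)-c|^2\big).$$
For $s=0$ and $c\neq0$ the middle expression is positive by Lemma \ref{flat}. For $s=s_\mu$ take $c=\tau(h)$, with $h$ from Proposition \ref{neg}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}(b) and (c)}
We start with (c). By Lemma \ref{hess} there are arbitrarily small $c$ with $f_{s_\mu}(c)<0$. Let $g=g_{s_\mu}+h(s_\mu,c)$. Neither the gauge terms nor $\tau$ involve $v$, so \eqref{first} shows that $R_g=0$ and $H_g=H_{s_\mu}$. Also $g^T=\gamma_{s_\mu}$. The gauge and penalty terms are nonnegative, so
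$$16\pi\big(m_{\rm ADM}(g)-m_{\rm ADM}(g_{s_\mu})\big)\le f_{s_\mu}(c)<0.$$
This proves (c).

By Lemma \ref{hess} and Lemma \ref{bif} of the appendix, there are $s_j\to s_*$ and nonzero $c_j\to0$ with $\nabla f_{s_j}(c_j)=0$. We have $s_*>0$, because the Hessian of $f_0$ is nondegenerate. Put $\mathbf h_j=\mathbf h(s_j,c_j)\ne0$. Then
$$(\hat g_j,\hat N_j)=(g_{s_j},N_{s_j})+\mathbf h_j$$
is a static vacuum solution with data $(\gamma_{s_j},H_{s_j})$. By Lemma \ref{fred} and elliptic regularity, these solutions are smooth and converge smoothly to $(g_{s_*},N_{s_*})$. For $g_{s_*}$ the mean curvature of the coordinate sphere of radius $r$ is at least a positive multiple of $1/r$. So the coordinate spheres of $\hat g_j$ have positive mean curvature for large $j$.

It remains to show that $\hat g_j$ and $g_{s_j}$ are not isometric for large $j$. Suppose that $\hat g_j=\Psi_j^*g_{s_j}$ along a subsequence. Then $\Psi_j$ restricts to an isometry of $\gamma_{s_j}$. This metric is rotationally symmetric and not round, so its isometries are generated by the rotations in $\varphi$ and the reflections $\varphi\mapsto-\varphi$ and $\vartheta\mapsto\pi-\vartheta$. All of these extend to isometries of $g_{s_j}$ preserving $N_{s_j}$. We may thus assume that $\Psi_j$ fixes $\partial S$ pointwise.

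Lemma \ref{pot}, applied to $\hat N_j-\Psi_j^*N_{s_j}$, shows that this difference vanishes. So the two solutions have the same second fundamental form $A$ and the same values of $N$ and $\nu(N)$ on $\partial S$.

The equation for $\mathbf h_j$ gives $L_{s_*}\mathbf h_j=o(\|\mathbf h_j\|)$, with norms as in \S2. Since $L_{s_*}$ is Fredholm, a subsequence of $\mathbf h_j/\|\mathbf h_j\|$ converges in $C^{m,\alpha}_q$ to a nonzero $(h,v)\in\ker L_{s_*}$. By Lemma \ref{gauge}, this pair solves the linearized static equations and has $\delta h=0$ and $\ell(h)=0$. Moreover the linearizations of $g^T$, $A$, $N$ and $\nu(N)$ in the direction $(h,v)$ vanish on $\partial S$.

The unique continuation theorem of An and Huang \cite[Theorem 5]{AH2} states that a $C^{2,\alpha}_q$ solution of the linearized static equations on $S$ with these vanishing Cauchy data has the form $(L_Xg,X(N))$ with $X\in\mathcal X^3$. By \eqref{iso}, the gauge conditions force $X=0$. This contradicts $(h,v)\ne0$, and (b) follows. \qed

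\section{Appendix}
\subsection{Proof of Lemma \ref{forms}}
We have $R'(h)=\dv\beta(h)-\langle Ric,h\rangle$. When $h^T=0$, the standard variation formula for the mean curvature gives
$$2H'(h)=-\beta(h)(\nu)-\dv_{\partial S}\omega_h.$$
The outward normal of $S$ is $-\nu$, so \eqref{bform} follows by integration by parts.

Write $\simeq$ for equality up to terms bounded like $\mathcal R(h)$, and write $N$ for $\bar N$. Up to curvature terms, $2Ein'(h)=-\Delta h+2\delta^*\dv h-\nabla^2\tr h-R'(h)\bar g$. The other terms of $E'(h,0)$ have the form $\nabla N\,\nabla h$ or $\nabla^2N\,h$. Therefore
\begin{align*}
2Q(h)\simeq{}&\int_SN\big(|\nabla h|^2-2|\delta h|^2+\langle\dv h,d\tr h\rangle-\tr h\,R'(h)\big)\\
&+\int_{\partial S}N\big(\langle h,\nabla_\nu h\rangle-2h(\nu,\dv h)+h(\nu,d\tr h)\big).
\end{align*}
On $\partial S$ put $p=h(\nu,\nu)=\tr h$, and let $T$ be the tangential trace of $\nabla_\nu h$. In the last bracket the terms containing $(\nabla_\nu h)(\nu,\cdot)$ cancel. Up to $O(|h|^2)$, what remains is
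$$p\,(T-2\dv_{\partial S}\omega_h)+\langle\omega_h,dp\rangle=2pH'(h)+\langle\omega_h,dp\rangle.$$
By the definition of $b$, this gives
$$2Q(h)\simeq\int_SN\big(|\nabla h|^2-2|\delta h|^2+\langle\dv h,d\tr h\rangle\big)+\int_{\partial S}N\langle\omega_h,dp\rangle+b(h,N\tr h).$$
On the other hand, \eqref{bform} gives
$$b(h,N\tr h)\simeq\int_SN\big(\langle\dv h,d\tr h\rangle-|d\tr h|^2\big)+\int_{\partial S}N\langle\omega_h,dp\rangle.$$
Eliminating the boundary integral between the last two formulas yields \eqref{Qform}. \qed

\subsection{Proof of Lemma \ref{geom}}
We work with \eqref{ZV2}. Put $\kappa=1-\mu^2$ and $J=\lambda^{-\kappa/2}\ge1$. A sphere $\{x=\text{const}\}$ has induced metric and unit normal
$$N^{-2}a\,(J^2d\vartheta^2+\sin^2\vartheta\,d\varphi^2),\qquad NJ^{-1}\partial_x.$$
We have $\partial_x\log N=\mu/a$ and $\partial_x\log\lambda=2x(1-\lambda)/a$. Differentiating the area element gives
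$$H=\frac N{aJ}\big[(1+\mu^2)x-2\mu+\kappa x\lambda\big]>0.$$
Next, $\partial_\vartheta\log J=\kappa\lambda\sin\vartheta\cos\vartheta/a$ and $a+\lambda\cos^2\vartheta=\lambda x^2$. So the Gauss curvature is
$$K=\frac{N^2}{aJ^2}\big(1+\cot\vartheta\,\partial_\vartheta\log J\big)=\Big(\frac N{aJ}\Big)^2\big(\mu^2a+\kappa x^2\lambda\big)>0.$$
It is larger than $N^2/a$ at the poles and smaller at the equator.

The sphere embeds in $\R^3$ as a convex surface of revolution. The square of its principal curvature along the parallels is $N^2(J^2-\cos^2\vartheta)/(aJ^2\sin^2\vartheta)$. Since $\sin^2\vartheta=a(1-\lambda)/\lambda$, this principal curvature equals $NP/(aJ)$, where
$$P=\sqrt{x^2-\varepsilon},\qquad\varepsilon=\frac{1-\lambda^{\mu^2}}{1-\lambda}\in(0,1).$$
Hence
$$H^0=\frac N{aJ}\Big[P+\frac{\mu^2a+\kappa x^2\lambda}P\Big].$$
For $x=1/s$ with $s\le s_\mu$ we have $\lambda\ge1-s^2\ge e^{-1/\mu}$, and therefore
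$$\varepsilon\le\frac{\mu^2\log(1/\lambda)}{1-\lambda}\le\mu^2\big(1+\log(1/\lambda)\big)\le\mu^2+\mu.$$
Using $x-\varepsilon\le P\le x$ and $a/x\ge x-1$, we conclude that
$$H^0-H\ge\frac N{aJ}(2\mu-\mu^2-\varepsilon)\ge\frac N{aJ}\,\mu(1-2\mu)>0.\qed$$

\subsection{A bifurcation lemma}
The following is a special case of the classical principle that a change of Morse index forces bifurcation for gradient systems; see \cite[Chapter 8]{MW}. We include a direct proof.

\begin{lemma}\label{bif}
Let $f_s$, $s\in[0,s_1]$, be a smooth family of functions on a ball about $0\in\R^d$, with $f_s(0)=0$ and $\nabla f_s(0)=0$. Suppose that $0$ is a local minimum of $f_0$ but not of $f_{s_1}$. Then there are $s_j\to s_*$ and nonzero $c_j\to0$ with $\nabla f_{s_j}(c_j)=0$.
\end{lemma}
\begin{proof}
Otherwise there is $r>0$ such that $0$ is the only critical point of each $f_s$ in $\bar B_r$. Choose $\eta>0$ with $|\nabla f_s|\ge\eta$ on $\bar B_r\setminus B_{r/2}$ for all $s$. Then choose $\epsilon<r/2$ with $|f_s|<\eta r/4$ on $B_\epsilon$ for all $s$. Let $U$ be the set of $s$ for which $0$ is a local minimum of $f_s$. Such a minimum is strict.

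Let $s\in U$. Consider the points of $B_\epsilon$ whose trajectory under $-\nabla f_s$ stays in $B_r$, and hence tends to $0$. They form an open set, since $0$ is asymptotically stable. Along their trajectories $0\le f_s<\eta r/4$. So these trajectories cannot cross from $\partial B_{r/2}$ to $\partial B_{3r/4}$, which would lower $f_s$ by at least $\eta r/4$. The set is therefore also closed in $B_\epsilon$, and equals $B_\epsilon$. Thus $f_s>0$ on $B_\epsilon\setminus\{0\}$.

As $\epsilon$ does not depend on $s$, the set $U$ is closed. It is also open. For $s'$ near $s\in U$ we have $f_{s'}>0$ on $\partial B_{\epsilon/2}$, so the minimum of $f_{s'}$ over $\bar B_{\epsilon/2}$ is attained at an interior critical point, which must be $0$. Hence $U=[0,s_1]$, a contradiction.
\end{proof}

\end{document}
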